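\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mass}{m_{\rm eff}}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\hq}{H_{{\rm f},q}}
\newcommand{\pf}{P_{\rm f}}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\is}{\inf\operatorname{spec}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\title{Mass renormalization in nonrelativistic QED with spin:\\
the power law beyond perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

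\begin{document}
\maketitle

\begin{abstract}
Hiroshima and Spohn asked whether the effective mass in nonrelativistic QED grows like $m(\Lambda/m)^\gamma$ with $0<\gamma<1$, where $m$ is the bare mass and $\Lambda$ the ultraviolet cutoff. For a spinless particle the answer is now known to be negative. We prove that the electron with spin $\frac12$ does obey such a law, up to exponentially large cutoffs. There is a constant $t_0>0$ such that, for small fine structure constant $\alpha$ and without infrared cutoff,
$$\frac{\mass}{m}=\Big(\frac{\Lambda}{m}\Big)^{16\alpha/3\pi}\big(1+O(\alpha)\big)
\qquad\text{uniformly in}\quad 1\le \frac\Lambda m\le \exp(t_0/\alpha).$$
Here $\mass$ is defined by the exact bottom of the spectrum of the Pauli--Fierz Hamiltonian. At the upper end of the range, every order of perturbation theory contributes a term that does not vanish as $\alpha\to0$.
\end{abstract}

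\section{Introduction}

In perturbative relativistic QED the bare mass of the electron depends on the ultraviolet cutoff only through logarithms, and these logarithms can be summed. Nonrelativistic QED has a self-adjoint Hamiltonian and no charge renormalization, so one can ask whether such a summation describes its true spectrum. The question was posed by Hiroshima and Spohn \cite{HS}. We answer it for the electron with spin, for all cutoffs below a scale that is exponentially large in $1/\alpha$.

We begin with the model. Put $\hbar=c=1$, and let $e>0$ be the charge and $\alpha=e^2/4\pi$. Let $\mathcal F$ be the symmetric Fock space over $L^2(\{|k|\le\Lambda\}\times\{1,2\})$, with vacuum $\Omega$, field energy $\hf=d\Gamma(|k|)$ and field momentum $\pf=d\Gamma(k)$. The vector potential at the electron is
\begin{equation}
A=\sum_{j=1,2}\int_{|k|\le\Lambda}f(k)\,\epsilon_j(k)\big(a(k,j)+a^*(k,j)\big)\,dk,
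\qquad f(k)=\frac{1}{(2\pi)^{3/2}\sqrt{2|k|}},
\end{equation}
where $\hat k=k/|k|,\epsilon_1(k),\epsilon_2(k)$ are real and orthonormal. At total momentum $P$ the Pauli--Fierz Hamiltonian on $\mathbb C^2\otimes\mathcal F$ is
\begin{equation}\label{H}
H(P)=\frac1{2m}D^2+\hf,\qquad D=\sigma\cdot(P-\pf-eA),
\end{equation}
with $\sigma$ the Pauli matrices. It is defined by its quadratic form. Since $A$ is $\hf^{1/2}$-bounded, this form is closed on the common domain of $|\pf|$ and $\hf^{1/2}$. The energy-momentum relation and the effective mass are given by
\begin{equation}\label{meff}
E(P)=\is H(P),\qquad \frac1{2\mass}=\lim_{P\to0}\frac{E(P)-E(0)}{P^2}.
\end{equation}

By scaling, $\mass/m=h(\lambda)$ depends only on $\alpha$ and $\lambda=\Lambda/m$. Hiroshima and Spohn observed that the case of interest is
\begin{equation}\label{law}
h(\lambda)\simeq b_0\lambda^\gamma,\qquad 0<\gamma<1,
\end{equation}
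because a positive bare mass $m\sim\Lambda^{-\gamma/(1-\gamma)}$ then keeps $\mass$ fixed. The natural guess for $\gamma$ comes from exponentiating the first order of perturbation theory. They tested this guess for a spinless particle and found, at order $\alpha^2$, a term $\sqrt\lambda$ in place of the required $(\log\lambda)^2$.

With spin the outcome is different. We prove in Theorem \ref{main} that, for some $t_0>0$ and all small $\alpha$,
\begin{equation}\label{result}
h(\lambda)=\lambda^{16\alpha/3\pi}\big(1+O(\alpha)\big)
\qquad\text{uniformly in}\quad 1\le\lambda\le\exp(t_0/\alpha).
\end{equation}
In this range the bare mass proposed in \cite{HS} makes the energy-momentum relation independent of the cutoff, up to a relative error that vanishes with $\alpha$. The range has the same form as the one below the Landau pole of relativistic QED, although our $t_0$ is small. We do not reach the limit $\Lambda\to\infty$ at fixed $\alpha$.

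The difficulty is that the interaction in \eqref{H} has size $\alpha\Lambda^2/m$, while $E(P)$ has to be located within a small fraction of $m$. No fixed order of perturbation theory is accurate enough, and with spin there is no diamagnetic inequality. We write the eigenvalue problem as a system of first order in $D$ and expand up to an order proportional to $1/\alpha$. This gives very accurate quasi-modes, but it does not exclude a state of lower energy with many photons. To exclude one, we connect $H(P)$ to a trivial problem by a \emph{monotone} family of Hamiltonians. A lower bound for one member of the family bounds the photon number of the low-lying states of the next. On such states the expansion applies, and it yields the next lower bound.

Here is what was known before. Hainzl and Seiringer \cite{HaS} computed the first order term of $h$ for \eqref{H}, which is $\frac{16\alpha}{3\pi}\log\lambda$ for large $\lambda$. They left open the behavior of the remainder for large $\Lambda$. Bach, Chen, Fr\"ohlich and Sigal \cite{BCFS}, Chen \cite{Ch}, and Fr\"ohlich and Pizzo \cite{FP} constructed the effective mass without infrared cutoff, for fixed $\Lambda$ and small $\alpha$. For the spinless model Futakuchi \cite{Fu} recently proved that $h(\lambda)\ge\lambda^{8/7-o(1)}$. This rules out \eqref{law} and confirms an expectation of Lieb and Loss \cite{LL}. For the model with spin, Hiroshima and Ito \cite{HI} state that the coefficient of $\alpha^2$ diverges like $-\lambda^2$, and they conclude that renormalization may fail. No such term survives in our expansion; see Remark \ref{rem}.

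Several of our tools are borrowed. The first order system is L\'evy-Leblond's \cite{Le}. The estimates on diagrams adapt the multiscale analysis of \cite{FMRS} and the counting argument of \cite{CR}. The logarithms are summed as in \cite{LAK}, and the infrared cutoff is removed by a version of Pizzo's iteration \cite{Pi,FP}.

Section 2 sets up the expansion in the presence of an infrared cutoff. Section 3 proves the lower bounds on the spectrum. In Section 4 we sum the leading logarithms. In Section 5 we remove the infrared cutoff and obtain the main theorem. The basic estimate on diagrams is proved in Appendix A.

\section{Perturbative expansions}
\subsection{Formulae}

We choose units in which $2m=\nu:=144$, so that $\Lambda\ge72$. Let $H_\kappa(P)$ be the operator \eqref{H} built from the photons with $\kappa\le|k|\le\Lambda$ only, and let $E_\kappa(P)=\is H_\kappa(P)$. In Sections 2--4 we take $\kappa=1$. Put
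$$L=1+\log_2\Lambda,\qquad n_0=\lfloor\delta/\alpha\rfloor,\qquad \varepsilon=\exp(-\delta/\alpha).$$
We assume $\alpha\le\alpha_0$ and $\alpha\log\Lambda\le2t_0$. The constants $\delta$, $t_0$ and $\alpha_0$ are chosen small, in this order. In particular $\alpha L\le\delta$. The letter $C$ denotes numerical constants, independent of all these parameters.

The monotone family is indexed by $q\in[1,2\Lambda]$. Let
$$\theta_q(k)=\min\{1,(|k|/q)^{3/2}\},\qquad \omega_q(k)=|k|-\frac16\int_1^q\theta_{q'}(k)\,dq'.$$
Since $\int_0^\infty\theta_{q'}(k)\,dq'=3|k|$, we have $|k|/2\le\omega_q(k)\le|k|$. Put $\NN_q=d\Gamma(\theta_q)$, $\hq=d\Gamma(\omega_q)$ and
\begin{equation}\label{Hq}
H^{(q)}(P)=D\,M(q+\hq)^{-1}D+\hq,\qquad M(r)=\nu+\frac{q^2-1}{r}.
\end{equation}
Then $H^{(1)}(P)=H_1(P)$. The operator $M(q+\hq)$ increases with $q$, and therefore
\begin{equation}\label{mono}
H^{(q)}(P)\ge H^{(2q)}(P)+\frac q{17}\NN_q .
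\end{equation}

We linearize $H^{(q)}(P)-z$ as
$$\LL=\mat{\hq-z}{D}{D}{-M}=T_0(p,r)-(q+z)\Pi_1+V,$$
where $p=P-\pf$, $r=q+\hq$, and
$$T_0(p,r)=\mat{r}{\sigma\cdot p}{\sigma\cdot p}{-M(r)},\quad \Pi_1=\mat1000,\quad V=-e\mat0{\sigma\cdot A}{\sigma\cdot A}0 .$$
For $\phi=(\phi_1,\phi_2)$ with finitely many photons,
\begin{equation}\label{schur}
(H^{(q)}(P)-z)\phi_1=(\LL\phi)_1+DM^{-1}(\LL\phi)_2 .
\end{equation}

\subsection{Diagrams}

A \emph{diagram} is a row of vertices, some of which are paired by \emph{chords} (photons). Consecutive vertices are joined by \emph{electron lines}. A nonempty interval of vertices is \emph{closed} if all its vertices are paired within it. It is a \emph{vertex part} if it has at least three vertices and all but one are paired within it.

A \emph{skeleton} is a diagram that is closed and has no other closed interval. A \emph{marked diagram} has at least one chord, one or two unpaired vertices called \emph{marks}, and no closed interval; moreover each of its electron lines lies under a chord. Putting a mark on an electron line of a skeleton gives a marked diagram.

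Let a momentum $p_0$ enter at the first vertex and let the chord $c$ carry $k_c$. The electron line $\ell$ then carries $p_\ell=p_0-\sum_{c\text{ over }\ell}k_c$. For $q\ge1$ put
$$d\tau_G=\prod_\ell\frac1{|p_\ell|+q}\ \prod_c\frac{1_{\{|k_c|\le\Lambda\}}\,dk_c}{|k_c|\,\theta_q(k_c)} .$$
Consider electron lines $\ell_1<\ell_2<\cdots$ and chords $c_i$ over $\ell_i$. This family is \emph{admissible} if, whenever $i<i'$, one of $c_i,c_{i'}$ has an endpoint between $\ell_i$ and $\ell_{i'}$. We also allow $c_1$ to be a fictitious \emph{outer chord}, which carries $p_0$, lies over all lines and has no endpoints. Put
$$\WW=\max_{\text{admissible families}}\ \prod_i\max\Big\{1,\frac{|k_{c_i}|}{|p_{\ell_i}|+q}\Big\},
\qquad \chi=\Big(\frac q{q+\min_{\ell,c}\{|p_\ell|,|k_c|\}}\Big)^{1/2}.$$

\begin{lemma}\label{graph}
The following bounds hold uniformly in $p_0$ and $q\ge1$.

\noindent{\rm(1)} Summing over the marked diagrams with $n$ chords and one mark, we have
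$$\sum_G\int\WW\,d\tau_G\le C^n(n+L)^n .$$
{\rm(2)} The bound improves to $C^n(n+L)^{n-1}$ if $\WW$ is replaced by $\chi\WW$, or if the sum runs over diagrams with two marks.

\noindent{\rm(3)} If $\WW$ is omitted, {\rm(1)} also holds when an arbitrary momentum enters at the mark. The diagrams with fewer than $n$ vertex parts then contribute at most $C^n(n+L)^{n-1}$.
\end{lemma}
\begin{proof} See Appendix A. \end{proof}

For $n\le n_0$ the two bounds, multiplied by $\alpha^n$, are at most $(C\delta)^n$ and $C\alpha(C\delta)^{n-1}$. Their sums over $1\le n\le n_0$ are thus $O(\delta)$ and $O(\alpha)$.

\subsection{The dressed propagator}

Let $S(p,r)$ be a $2\times2$ block matrix that also depends on $q$, defined for $p\in\mathbb R^3$ and $r\ge q/2$. Let $\Sigma_n(p_0,r_0)$ be the sum of the contractions of $VSV\cdots SV$ along all skeletons with $n$ chords. Here the line $\ell$ carries $S(p_\ell,r_\ell)$, with
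$$r_\ell=r_0+\sum_{c\text{ over }\ell}\omega_q(k_c).$$
Put $\Sigma=\sum_{n=1}^{n_0}\Sigma_n$. We want to solve the truncated Dyson equation
\begin{equation}\label{dyson}
S^{-1}=T=T_0-X,\qquad X=\Sigma-\Sigma_{11}(0,q)\,\Pi_1 .
\end{equation}
Two-digit subscripts always denote blocks. We use the weights
$$\mu=q+\sqrt r,\qquad s=|p|+\mu,\qquad u=1+\frac rs,\qquad w=\frac Ms,\qquad \bar w=\frac\mu r .$$
Both $M$ and $\bar w$ decrease in $r$. Moreover $Mr$ is comparable to $\mu^2$, $w\le C\bar w$, and $u\bar w\le C$.

The symbol $\preceq$ means that the norm of each block is bounded by the corresponding entry. Let $\|X\|$ be the least $c$ such that
\begin{equation}\label{norm}
X\preceq cs\mat u11w,\qquad \partial X\preceq c\mat u11{\bar w},\qquad
\partial_rX\preceq c\mat1{\bar w}{\bar w}{\bar w^2},
\end{equation}
where $\partial$ is any of $\partial_{p_i}$, $\partial_{p_i}\partial_{p_j}$, $\partial_q$. We work in the Banach space of those $X$ that have these continuous derivatives, are Hermitian and rotation covariant, and have diagonal blocks even and off-diagonal blocks odd in $p$. The diagonal blocks are then real scalars, and the off-diagonal blocks are multiples of $\sigma\cdot p$. The map $X\mapsto\Sigma$ preserves these symmetries.

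\begin{lemma}\label{prop}
Equation \eqref{dyson} has a solution with $\|X\|\le C\delta$. It satisfies
\begin{equation}\label{Sbound}
S\preceq\frac Cs\mat w11u,\qquad \partial S\preceq\frac C{s^2}\mat{\bar w}11u,\qquad
\partial_rS\preceq\frac C{s^2}\mat{\bar w^2}{\bar w}{\bar w}1,
\end{equation}
and $|\Sigma_n(p,r)|\le(C\delta)^n(|p|+r+\Lambda)^2$. The number
$$z_q=-q-\Sigma_{11}(0,q)$$
satisfies $|dz_q/dq|\le2$, and $z_q<0$ for $q\ge\Lambda$.
\end{lemma}

\begin{proof}
We have $\|T_0\|\le C$ and
$$T_0^{-1}=\frac1{p^2+Mr}\mat M{\sigma\cdot p}{\sigma\cdot p}{-r}.$$
Let $\|X\|$ be smaller than a suitable numerical constant. Then the Neumann series and $u\bar w\le C$ give \eqref{Sbound}. The difference of two such propagators obeys the same bounds with an extra factor $\|X-X'\|$.

Expand a diagram in blocks. We call a line a \emph{$u$-line} if it carries a $22$ block and a \emph{$w$-line} if it carries a $11$ block. Since $V$ is off-diagonal, these two kinds alternate along the row, with off-diagonal lines in between. In $\Sigma_{11}$ the first and the last of them are $u$-lines, and in $\Sigma_{22}$ they are $w$-lines. In $\Sigma_{12}$ and $\Sigma_{21}$ their numbers are equal.

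Let $\ell$ be a $u$-line and $\ell'$ a neighboring $w$-line, with $d$ vertices between them. If $r_\ell\le r_{\ell'}$, then $r_\ell\bar w_{\ell'}\le\mu_\ell$, and we put $k_c=0$. Otherwise let $c$ be the chord of largest momentum that lies over $\ell$ and not over $\ell'$. It has an endpoint between the two lines, and $r_\ell\le r_{\ell'}+d|k_c|$. In both cases
\begin{equation}\label{pair}
u_\ell\bar w_{\ell'}\le\frac{\mu_\ell}{s_\ell}+\bar w_{\ell'}\Big(1+\frac{d|k_c|}{s_\ell}\Big)
\le C^{d}\max\Big\{1,\frac{|k_c|}{s_\ell}\Big\}.
\end{equation}
Suppose that we form disjoint neighboring pairs in such a way that all pairs in the order $(u,w)$ precede all pairs in the order $(w,u)$. The resulting $(\ell,c)$ form an admissible family. Hence the product of the factors \eqref{pair} is at most $C^n\WW$.

\medskip\noindent
{\bf(1)} In $\partial\Sigma$ we put the mark on a differentiated line, which accounts for its factor $s^{-2}$. If a second line is differentiated, we use $s^{-2}\le s^{-1}$ there. The derivative $\partial_q$ also acts on $r_\ell$. This gives $\partial_rS$ times a factor at most $n$, and $\partial_rS$ obeys the bound for $\partial S$.

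In the off-diagonal blocks all $u$- and $w$-lines can be paired. In the $22$ block the first $w$-line is left over, and $\bar w_\ell\le\bar w_0$; the index $0$ refers to $(p_0,r_0)$. In the $11$ block the first $u$-line $\ell$ is left over. If $c$ is the chord of largest momentum over it, then
$$u_\ell\le1+\frac{r_0+n|k_c|}{s_\ell}\le Cn\,u_0\max\Big\{1,\frac{|p_0|}{s_\ell},\frac{|k_c|}{s_\ell}\Big\},$$
because $r_0\le u_0s_0\le u_0(|p_0|+s_\ell)$. All the pairs to the right of $\ell$ are in the order $(w,u)$. We may therefore add $\ell$ to the family, with $c$ or with the outer chord. Lemma \ref{graph}(1) now shows that $\partial\Sigma_n$ obeys the second bound in \eqref{norm} with $c=(C\delta)^n$.

\medskip\noindent
{\bf(2)} In $\partial_r\Sigma$, the bound on the marked line is the product of the column $s^{-1}(\bar w,1)^T$ and the row $s^{-1}(\bar w,1)$. We regard these as two lines, each of which is a $w$-line or off-diagonal. On either side of the mark the nearest diagonal line is then a $w$-line. Pair the lines from the mark outwards. A $w$-line is left over on one side exactly when the external index on that side is $2$. This gives the third bound in \eqref{norm} with $c=(C\delta)^n$.

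\medskip\noindent
{\bf(3)} In $\Sigma_{22}$ the first $w$-line is bounded by $CM(r_0)/s_\ell^2$. We mark it and pair the others, and obtain $|\Sigma_{22}|\le C\delta M$. The off-diagonal blocks vanish at $p=0$, so by (1) they are at most $C\delta|p|$. For the $11$ block we integrate from $(0,q)$ to $(p,q)$, where $u\le2$, and then to $(p,r)$. This gives
$$|\Sigma_{11}(p,r)-\Sigma_{11}(0,q)|\le C\delta(|p|+r)\le C\delta su .$$
By (1) and (2), the total $q$-derivative of $\Sigma_{11}(0,q)$ is $O(\delta)$.

\medskip
Thus the right side of the second equation in \eqref{dyson} has norm at most $C\delta$. The estimates are multilinear in the lines, so its Lipschitz constant is also at most $C\delta$. The contraction principle gives the solution, and $|dz_q/dq|\le1+C\delta$.

Finally, we can mark the first line of an undifferentiated skeleton at the cost of a factor $|p_0|+\Lambda+q$. This gives the bound on $\Sigma_n$. It also gives $|\Sigma_{11}(0,q)|\le C\delta q$ for $q\ge\Lambda$.
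\end{proof}

For $q=1$ every line of a skeleton has $r_\ell\ge r_0+1$. Hence \eqref{dyson} extends $\Sigma$, $X$ and $T$ to $r\ge-\frac12$. Their bounds persist, with the weights evaluated at $\max\{r,\frac12\}$.

\section{Ground state energy and spectral gap}
\subsection{An approximate inverse}

Let $|P|\le5\Lambda$, and let $\Pi_\Omega$ be the projection onto $\mathbb C^2\otimes\Omega$. We treat two operators $\hat H$ at once.
\begin{itemize}
\item[(A)] $\hat H=H^{(q)}(P)-z_q$. Here $r=q+\hq$ and $\hat T=T(p,r)$.
\item[(B)] $\hat H=H_1(P)+\Pi_\Omega-z$, with $q=1$ and $z_1\le z\le z_1+\frac54$. Here $r=\hf+1+z_1-z$ and $\hat T=T(p,r)+\Pi_\Omega\Pi_1$.
\end{itemize}
In both cases the linearization of $\hat H$ is
$$\LL=\hat T+\Sigma(p,r)+V,$$
and \eqref{schur} holds with $\hat H$ on the left. Put $\hat S=\hat T^{-1}$. It equals $S(p,r)$, except on the vacuum in case (B). There $\hat T=T_0(P,r+1)-X(P,r)$, so the first bound in \eqref{Sbound} holds with $r+1$ in place of $r$. We use this value of $r$ in the estimates.

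Bring $(-\hat SV)^n$ into normal order, using the commutation relations and the pull-through formula. The terms are labelled by diagrams with $n$ vertices, read in the order in which the operators act. Each unpaired vertex emits or absorbs a photon. Let $U_n$ be the sum of the terms without a closed interval, with $U_0=1$, and let $U=\sum_{n=0}^{n_0}U_n$.

\begin{lemma}\label{par}
We have $\LL U=\hat T+R$, where
$$\|R\phi\|+\|DM^{-1}(R\phi)_2\|\le\varepsilon\|\phi\|$$
for all $\phi$ in the spectral subspace $\{\NN_q\le136\}$.
\end{lemma}

\begin{proof}
Append a vertex to a diagram without closed intervals. Any closed interval of the new diagram ends at the new vertex. There is at most one, since the difference of two would be closed, and so it is a skeleton. Conversely, append a skeleton to a diagram without closed intervals and delete the last vertex. The result has no closed interval. The inner lines of a skeleton always carry a photon, so $\hat S=S$ on them. Hence
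$$-VU_n=\hat TU_{n+1}+\sum_{1\le l\le(n+1)/2}\Sigma_lU_{n+1-2l}.$$
Summing over $n\le n_0$ gives
\begin{equation}\label{R}
R=-\hat TU_{n_0+1}+\sum_{n,l\le n_0,\ n+2l>n_0+1}\Sigma_lU_n .
\end{equation}

We have $\hf\le C\Lambda^{3/2}\NN_q$, and $U_n$ increases $\NN_q$ by at most $n$. Thus $\hat T$ and $D$ cost only powers of $\Lambda$ and of the order. It suffices to prove
\begin{equation}\label{Un}
\|U_n\phi\|^2\le\Lambda^C(C\delta)^n\|\phi\|^2,\qquad 1\le n\le n_0+1.
\end{equation}
Indeed \eqref{R} and Lemma \ref{prop} then give the bound $\Lambda^C(C\delta)^{n_0/2}$. This is at most $\varepsilon$ if $C\delta\le\exp(-4)$ and $t_0/\delta$ is small.

Suppressing polarizations, write $U_n$ as a sum over $i,i'$ of
$$\int a^*(k_1)\cdots a^*(k_i)\,\varphi(k,k';\pf,\hq)\,a(k'_1)\cdots a(k'_{i'})\,dk\,dk',$$
with $\varphi$ symmetric in $k$ and in $k'$. We may restrict $\varphi$ to incoming configurations with $\NN_q\le136$. For every $\psi$,
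$$\frac1{i!}\int\|a(k_1)\cdots a(k_i)\psi\|^2\prod_j\theta_q(k_j)\,dk\le(\psi,\exp(\NN_q)\psi).$$
By the Schwarz inequality it is therefore enough to bound
\begin{equation}\label{ker}
i!\,i'!\int|\varphi|^2\prod_j\frac{dk_j}{\theta_q(k_j)}\prod_j\frac{dk_j'}{\theta_q(k'_j)}
\end{equation}
by $\Lambda^C(C\delta)^n$, uniformly in the values of $\pf$ and $\hq$.

In each diagram, pair every $w$-line with the next $u$-line. The at most two lines left over cost $Cn\Lambda^{3/2}$. Inequality \eqref{pair} holds, with $c$ the photon of largest momentum that is created between $\ell'$ and $\ell$ and still present at $\ell$. If $c$ is a chord, we include $(\ell,c)$ in the admissible family.

Otherwise $c$ is emitted. Since $r_\ell>r_{\ell'}$, we have $\mu_{\ell'}\le s_\ell$, and the middle expression in \eqref{pair} is at most $C^d\max\{1,|k_c|/r_{\ell'}\}$. Now $r_{\ell'}\ge|k|/2$ for every photon $k$ emitted earlier. The product of these factors therefore telescopes, and it is at most $C^n\Lambda$.

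The resulting majorant depends on $\pf$ only through the incoming electron momentum $p_0$, and not on $\hq$. Replace $p_0$ by the nearest point of $\mathbb Z^3$, at a cost $C^n$, and sum over the at most $\Lambda^C$ possible points.

For fixed $p_0$, expand the square in \eqref{ker}. We get a sum over two diagrams, together with a matching of their emitted photons and a matching of their absorbed photons. Write the first diagram, then a mark, then the second diagram reversed, and draw the matchings as chords. Change the sign of the absorbed momenta. The result is a marked diagram with $n$ chords and one mark, and each such diagram arises at most $2^n$ times. The union of the two families is admissible, because each of their chords has both ends on one side of the mark. Lemma \ref{graph}(1) gives \eqref{Un}.
\end{proof}

\subsection{Lower bounds}

\begin{proposition}\label{lower}
For all $P\in\mathbb R^3$ we have $H_1(P)\ge z_1$. For $|P|\le1$ we have $H_1(P)+\Pi_\Omega\ge z_1+\frac54$.
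\end{proposition}

\begin{proof}
Let $|P|\le5\Lambda$. We first show that, in cases (A) and (B), the two statements
\begin{equation}\label{imposs}
\is\hat H=0,\qquad \hat H\ge-4q+\frac q{17}\NN_q
\end{equation}
cannot both hold. Suppose they do, and take unit vectors $\Psi_j$ with $\|\hat H\Psi_j\|\to0$. Then $(\Psi_j,\NN_q\Psi_j)\le68+o(1)$. So the part $\psi_j$ of $\Psi_j$ in $\{\NN_q\le136\}$ satisfies $\|\psi_j\|^2\ge\frac12-o(1)$. Let $\Phi_j$ be the first component of $U\hat S(\psi_j,0)$. This sequence is bounded, and $\|\hat H\Phi_j-\psi_j\|\le C\varepsilon$ by Lemma \ref{par} and \eqref{schur}. Hence
$$\|\psi_j\|^2=(\Psi_j,\psi_j)\le|(\hat H\Psi_j,\Phi_j)|+C\varepsilon=o(1)+C\varepsilon,$$
which is a contradiction.

The function $q\mapsto\is H^{(q)}(P)-z_q$ is continuous, because the forms \eqref{Hq} at $q$ and $q'$ agree up to a factor $1+O(|q-q'|)$. It is positive for $q\ge\Lambda$, where $z_q<0$. Suppose that it has a zero, and let $q$ be the largest one. Then
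$$H^{(2q)}(P)\ge z_{2q}\ge z_q-2q,$$
and \eqref{mono} gives \eqref{imposs} in case (A). So there is no zero, and $H^{(q)}(P)\ge z_q$ for all $q$.

In particular $H_1(P)\ge z_1-2+\NN_1/17$. If $z=\is(H_1(P)+\Pi_\Omega)$ were at most $z_1+\frac54$, we would obtain \eqref{imposs} in case (B).

It remains to consider large $P$. Since $z_\Lambda<0$, we have $z_1\le2\Lambda$. A unit vector of energy at most $2\Lambda$ satisfies $\|D\Psi\|\le2\Lambda$, $|(\Psi,\pf\Psi)|\le2\Lambda$ and $|(\Psi,eA\Psi)|\le Ce\Lambda$. But $\operatorname{Re}(\sigma\Psi,D\Psi)=(\Psi,(P-\pf-eA)\Psi)$. This forces $|P|\le5\Lambda$.
\end{proof}

\section{Effective mass}
\subsection{Leading logarithms}

From now on $T$ and $S$ are taken at $q=1$. For $x\ge1$ put
$$Z(x)=\max\{1,\Lambda/x\}^{2\alpha/\pi}.$$
Then $1\le Z\le1+C\delta$ and $|Z(x)-Z(x')|\le C\alpha|\log(x/x')|$.

We first sum an explicit model of the diagrams. Fix $\mu_0\ge1$ and put
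$$\tilde s=|p|+\mu_0,\qquad \tilde S(p)=Z(\tilde s)^{1/3}\,\frac{\sigma\cdot p}{\tilde s^{2}}.$$
Let $y=1$, or let $y=\sigma\cdot\eta$ with $|\eta|=1$. Put $c_y=1$ in the first case and $c_y=-\frac13$ in the second. Let $\Gamma_y(p,p')$ be $y$ plus the sum of all marked diagrams with one mark and at most $n_0$ chords. The lines carry $\tilde S$, the paired vertices carry $ef(k)\sigma\cdot\epsilon_j(k)$, and the mark carries $y$. The electron momenta at the two ends are $p$ and $p'$.

\begin{lemma}\label{static}
We have $\Gamma_y(p,p')=Z(x)^{c_y}y+O(\alpha)$ with $x=|p|+|p'|+\mu_0$, uniformly in $p,p',\mu_0$.
\end{lemma}

\begin{proof}
For an interval $J$, let $d(J)\ge1$ be the number of its vertices not paired within it. It has the parity of $|J|$. If $J_1$ and $J_2$ overlap and neither contains the other, then $d(J_1)+d(J_2)$ is at least $d(J_1\cap J_2)+d(J_1\cup J_2)$ and at least $d(J_1\setminus J_2)+d(J_2\setminus J_1)$. For two vertex parts this would make $|J_1\cap J_2|$, $|J_1\setminus J_2|$ and $|J_1|$ all odd. So vertex parts are nested or disjoint.

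Each vertex part has a chord that lies in no smaller one. Contract the maximal proper vertex parts of a diagram with $n$ chords. If more than one chord remains, the diagram has fewer than $n$ vertex parts. By Lemma \ref{graph}(3) these diagrams contribute $O(\alpha)$. The others are obtained, each exactly once, by inserting three marked diagrams or bare vertices into the diagram with one chord. Insertions of total order above $n_0$ contribute $O((C\delta)^{n_0})$. Hence
\begin{multline*}
\Gamma_y(p,p')=y+e^2\sum_j\int_{1\le|k|\le\Lambda} f(k)^2\,\Gamma_{\sigma\cdot\epsilon_j}(p,p-k)\,\tilde S(p-k)\\
\times\Gamma_y(p-k,p'-k)\,\tilde S(p'-k)\,\Gamma_{\sigma\cdot\epsilon_j}(p'-k,p')\,dk+O(\alpha).
\end{multline*}

The region $|k|\le2x$ contributes $O(\alpha)$. Indeed, one of the denominators $|k|$, $\tilde s(p-k)$, $\tilde s(p'-k)$ is at least $x/4$, and the other two are handled by the Schwarz inequality.

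Let $\EE$ be the supremum of the error in the lemma; it is finite by Lemma \ref{graph}(3). For $|k|>2x$ the powers of $Z$ in the two outer vertices cancel those in the two lines. The matrix in the integrand is therefore
$$|k|^{-2}\Big(Z(|k|)^{c_y}(\sigma\cdot\epsilon_j)(\sigma\cdot\hat k)\,y\,(\sigma\cdot\hat k)(\sigma\cdot\epsilon_j)+O\big(\EE+\alpha+x/|k|\big)\Big).$$
The sum over $j$ of the product of matrices is $2$ for $y=1$, and $-2(\sigma\cdot\hat k)(\hat k\cdot\eta)$ for $y=\sigma\cdot\eta$. Its angular average is $2c_yy$. Thus, for $x\le\Lambda$,
$$\Gamma_y=y+c_yy\,\frac{2\alpha}\pi\int_x^\Lambda Z(t)^{c_y}\frac{dt}t+O(\alpha+\delta\EE)=Z(x)^{c_y}y+O(\alpha+\delta\EE).$$
For $x>\Lambda$ the integral is absent. So $\EE\le C\alpha+C\delta\EE$, and the lemma follows.
\end{proof}

\begin{lemma}\label{logs}
Uniformly in $p$ and $r\ge-\frac12$,
\begin{equation}\label{ZZZ}
\partial_{p_i}T_{12}=Z(s)^{-1/3}\sigma_i+O(\alpha),\quad
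\partial_rT_{11}=Z(s)+O(\alpha),\quad
T_{22}=-\nu Z(s)+O(\alpha).
\end{equation}
Moreover $\partial_{p_i}\partial_{p_j}T_{11}=O(\alpha)$ for $r\le1$.
\end{lemma}

\begin{proof}
Let $\EE$ be the supremum of the three errors in \eqref{ZZZ}. Fix $(p_0,r_0)$ and let $\mu_0$ be the value of $\mu$ there. We use Lemma \ref{graph} with $\mu_0$ in place of $q$. This is allowed because $s_\ell\ge\tilde s_\ell=|p_\ell|+\mu_0$.

If $c$ is the chord of largest momentum over $\ell$, then $r_\ell\ge(\mu_0+|k_c|)/C$ and $\mu_\ell\le\mu_0+\sqrt{n|k_c|}$. Hence
\begin{equation}\label{pin}
\bar w_\ell\le C\chi,\qquad \frac{\mu_\ell}{\tilde s_\ell}\le2\sqrt n\,\chi\max\Big\{1,\frac{|k_c|}{\tilde s_\ell}\Big\}.
\end{equation}

\noindent
{\bf(1)} Consider $\partial_{p_i}\Sigma_{12}$, $\partial_r\Sigma_{11}$ and $\Sigma_{22}$, marked and paired as in the proof of Lemma \ref{prop}. For a term with at least one pair, multiply out the middle expressions in \eqref{pair}. A product that contains a factor $\bar w$ is at most $C^n\chi\WW$ by the first bound in \eqref{pin}. The remaining product is at most one of its factors $\mu_\ell/s_\ell$, and the second bound applies. By Lemma \ref{graph}(2), the terms with a pair add up to $O(\alpha)$.

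\medskip\noindent
{\bf(2)} In the terms without a pair, all unmarked lines are off-diagonal. The marked line carries, respectively,
$$\partial_{p_i}S_{21}\simeq-S_{21}(\partial_{p_i}T_{12})S_{21},\quad
\partial_rS_{22}\simeq-S_{21}(\partial_rT_{11})S_{12},\quad
S_{11}\simeq-S_{12}T_{22}S_{21}.$$
The first two relations come from $\partial S=-S(\partial T)S$, and the third from $S=STS$ and $ST=TS=1$. The errors are $O(u\bar w/s^2)$. Since $u\bar w=\bar w+\mu/s$, they contribute $O(\alpha)$ as in (1).

Integrating $\partial_pT_{12}$ from $0$ to $p$ gives $T_{12}=Z(s)^{-1/3}\sigma\cdot p+O((\EE+\alpha)|p|)$. Also $T_{12}S_{21}=1-T_{11}S_{11}=1+O(\mu/s)$. Multiplying by $\sigma\cdot p/s^2$, we find
$$|S_{21}(p_\ell,r_\ell)-\tilde S(p_\ell)|\le\frac C{\tilde s_\ell}\Big(\EE+\alpha+\frac{\mu_\ell}{\tilde s_\ell}\Big).$$
The same holds for $S_{12}=S_{21}^*$. By Lemma \ref{static}, the matrices $\partial_{p_i}T_{12}$, $\partial_rT_{11}$ and $-T_{22}/\nu$ at the mark differ from $\Gamma_y(p_\ell,p_\ell)$ by $O(\EE+\alpha+\mu_\ell/\tilde s_\ell)$. Here $y=\sigma_i,1,1$ respectively. We make these replacements one at a time. By \eqref{pin} and Lemma \ref{graph}, the total error is $O(\alpha+\delta\EE)$.

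Each of the three matrices at $(p_0,r_0)$ has now become $y$ plus the sum of the skeletons with lines $\tilde S$ and one insertion of $\Gamma_y$. Every marked diagram with one mark arises exactly once in this way: the insertion is the largest proper vertex part containing the mark, or else the mark itself. So the sum is $\Gamma_y(p_0,p_0)+O((C\delta)^{n_0})$. Lemma \ref{static} gives $\EE\le C\alpha+C\delta\EE$, which proves \eqref{ZZZ}.

\medskip\noindent
{\bf(3)} Let $\KK_lY$ be the sum of the skeletons with $l$ chords in which one line $S$ is replaced by $SYS$. Then $Y=\partial_{p_i}T$ solves $Y=\partial_{p_i}T_0+\sum_{l\le n_0}\KK_lY$. Consider the space of those $Y$ for which $Y$ and $\partial_pY$ obey the second bound in \eqref{norm}. By step (1) of the proof of Lemma \ref{prop}, $\KK_l$ has norm at most $(C\delta)^l$ on this space. Iterating, we see that $\partial_{p_i}T-\partial_{p_i}T_0$ equals, up to $O((C\delta)^{n_0})$ in this space, the sum of the marked diagrams with at most $n_0$ chords, lines $S$, and the constant off-diagonal matrix $\partial_{p_i}T_0$ at the mark.

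Differentiating once more gives diagrams with two marks. We pair their lines as in the proof of Lemma \ref{prop} and note that $u_0\le C$ for $r_0\le1$. Lemma \ref{graph}(2) gives the last assertion.
\end{proof}

\subsection{The energy-momentum relation}

The product of $\sigma_2$ and complex conjugation is antiunitary, has square $-1$, and anticommutes with $D$. It therefore commutes with $H_\kappa(P)$, and all eigenvalues have even multiplicity. This is Kramers degeneracy \cite{LMS}.

\begin{proposition}\label{hard}
Let $|P|\le1$. Then $E_1(P)$ is a twofold eigenvalue of $H_1(P)$, separated from the rest of the spectrum by a gap of at least $\frac1{10}$. Moreover $E_1(P)\le z_1+2$, and
\begin{equation}\label{disp}
E_1(P)-E_1(0)=\frac{P^2}{\nu}\Lambda^{-16\alpha/3\pi}+O(\alpha P^2+\varepsilon).
\end{equation}
\end{proposition}

\begin{proof}
Let $Z=Z(1)$ and $-\frac12\le r\le1$. The function $T_{11}$ is even in $P$. By Lemma \ref{logs}, the scalar Schur complement of $T(P,r)$ is
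$$T_{11}-T_{12}T_{22}^{-1}T_{21}=T_{11}(0,r)+\big(\nu^{-1}Z^{-5/3}+O(\alpha)\big)P^2 .$$
Here $T_{11}(0,1)=1$ and $\partial_rT_{11}(0,r)=Z+O(\alpha)=1+O(\delta)$. So the Schur complement has a zero $r(P)\in(-\frac18,\frac18)$, and
\begin{equation}\label{root}
r(0)-r(P)=\big(\nu^{-1}Z^{-8/3}+O(\alpha)\big)P^2,\qquad Z^{8/3}=\Lambda^{16\alpha/3\pi}.
\end{equation}

Take case (B) with $z=z_1+1-r(P)$. Let $\phi=(\xi,\xi')\otimes\Omega$, where $(\xi,\xi')$ is a null vector of $T(P,r(P))$ with $|\xi|=1$. A diagram without closed intervals has an unpaired vertex, so $\Pi_\Omega U\phi=\phi$. Lemma \ref{par} then gives $(\LL-\Pi_\Omega\Pi_1)U\phi=R\phi$. By \eqref{schur}, the first component $\Phi$ of $U\phi$ satisfies
$$\|\Phi\|\ge1,\qquad\|(H_1(P)-z)\Phi\|\le C\varepsilon .$$
Thus $H_1(P)$ has spectrum within $C\varepsilon$ of $z$, and $z<z_1+\frac98$.

By Proposition \ref{lower} and the min-max principle, the spectral subspace of $H_1(P)$ below $z_1+\frac54$ has dimension at most two. By Kramers degeneracy it belongs to a single eigenvalue. Hence $E_1(P)=z+O(\varepsilon)$, and \eqref{disp} follows from \eqref{root}.
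\end{proof}

\section{Main theorem}

We return to the operator \eqref{H}, which has no infrared cutoff.

\begin{theorem}\label{main}
There are positive constants $\alpha_0,t_0,c,C$ with the following property. If $\alpha\le\alpha_0$ and $1\le\Lambda/m\le\exp(t_0/\alpha)$, then the limit \eqref{meff} exists and
$$\Big|\frac{\mass}m-\Big(\frac\Lambda m\Big)^{16\alpha/3\pi}\Big|\le C\alpha .$$
Furthermore, for $|P|\le cm$,
$$\Big|E(P)-E(0)-\frac{P^2}{2\mass}\Big|\le C\sqrt\alpha\,\frac{P^2}m .$$
\end{theorem}

Inserting the bare mass proposed in \cite{HS} gives the following statement.

\begin{corollary}
Let $\alpha\le\alpha_0$, $\gamma=16\alpha/3\pi$ and $m^*>0$. For $m^*\le\Lambda\le m^*\exp(t_0/2\alpha)$ choose $m=m^*(m^*/\Lambda)^{\gamma/(1-\gamma)}$. Then, uniformly in $\Lambda$ and $|P|\le cm$,
$$\mass=m^*\big(1+O(\alpha)\big),\qquad E(P)-E(0)=\frac{P^2}{2m^*}\big(1+O(\sqrt\alpha)\big).$$
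\end{corollary}

To prove Theorem \ref{main} we must add the photons with $|k|<1$, with constants independent of $\Lambda$. They couple to the velocity of the electron, which Proposition \ref{lower} controls because it holds for all $P$.

\subsection{Soft photons}

We again use the units of Section 2. Put $v_\kappa(P)=\nabla_PH_\kappa(P)$. We omit the argument $P$ when it is $0$, and $\eta$ denotes an arbitrary unit vector.

Let $0\le\kappa'<\kappa\le1$. For the photons with $\kappa'\le|k|<\kappa$, let $K$ be the momentum and $F$ the energy, so that $|K|\le F$. Let $Y$ and $B$ be $e$ times their vector potential and magnetic field, and let $Y_+$ and $Y_-$ be the creation and annihilation parts of $Y$. Put
$$H^+(P)=H_\kappa(P-K)+F,\qquad v^+(P)=v_\kappa(P-K).$$
By transversality, $H_{\kappa'}(P)=H^+(P)+W_1(P)+W_2$, where
$$W_1(P)=-v^+(P)\cdot Y_--Y_+\cdot v^+(P)-\nu^{-1}\sigma\cdot B,\qquad W_2=\nu^{-1}Y^2 .$$
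For $Q>0$ we write $\|W\|_Q=\|Q^{-1/2}WQ^{-1/2}\|$.

\begin{lemma}\label{soft}
{\rm(1)} For all $\kappa\le1$, $P\in\mathbb R^3$ and $x\ge0$,
\begin{equation}\label{vel}
H_\kappa(P)\ge E_\kappa-3,\qquad \pm\eta\cdot v_\kappa(P)\le\frac{H_\kappa(P)-E_\kappa+4+x}{12\sqrt{1+x}} .
\end{equation}
{\rm(2)} Let $Q=H^+(P)-\zeta$ with $\zeta\le E_\kappa$. Suppose that $Q\ge(F+\kappa)/2$ and that $\pm\eta\cdot v^+(P)\le J(F+\kappa)^{-1/2}Q$ for some $J\ge1$. Then
$$\|W_1(P)\|_Q\le CeJ\sqrt\kappa,\qquad\|W_2\|_Q\le Ce^2\kappa,\qquad\|Y\|_Q\le Ce .$$
\end{lemma}

\begin{proof}
We have $H_\kappa(P\mp t\eta)=H_\kappa(P)\mp t\,\eta\cdot v_\kappa(P)+t^2/\nu$. Taking $t=12\sqrt{1+x}$ shows that the first inequality in \eqref{vel} implies the second. For $\kappa=1$ the first one holds by Propositions \ref{lower} and \ref{hard}.

Next we derive (2) from \eqref{vel} at the same $\kappa$. The standard estimate
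$$\|Y\psi\|+\kappa^{-1}\|B\psi\|\le Ce\sqrt\kappa\,\|(F+\kappa)^{1/2}\psi\|$$
handles every term except $v^+\cdot Y_-$ and its adjoint. Regard $Q=Q(K,F)$ as an operator-valued function of $K$ and $F$. By \eqref{vel} and $Q\ge\kappa/2$, we have $Q(K,F)\le CQ(K+k,F+|k|)$ for $|k|\le\kappa$. The Schwarz inequality and the pull-through formula then give
\begin{align*}
\|(F+\kappa)^{-1/2}Q^{1/2}Y_-\psi\|^2
&\le Ce^2\kappa\int_{\kappa'\le|k|<\kappa}|k|\,\|(F+\kappa)^{-1/2}Q^{1/2}a(k)\psi\|^2dk\\
&\le Ce^2\kappa\,\|Q^{1/2}\psi\|^2 .
\end{align*}
Together with the hypothesis on $v^+$, this proves (2).

Finally, apply (2) with $\kappa=1$, $\zeta=z_1-1$ and $J=1$. The hypotheses hold for every $P$, by Proposition \ref{lower} and by \eqref{vel} with $x=F$. We get $H_{\kappa'}(P)\ge z_1-Ce$ and $E_{\kappa'}\le z_1+2+Ce$. This proves (1) for all $\kappa'<1$.
\end{proof}

\subsection{Removal of the infrared cutoff}

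We use the following standard fact \cite[Ch.~VII, \S4]{Ka}. Let $H$ have a twofold lowest eigenvalue $E$ with a gap of at least $\beta/2$. Let a form $W$ depend analytically on complex parameters, with $\|W\|_{H-E+\beta}\le b$ for a small constant $b$. Then $H+W$ has two eigenvalues within $Cb\beta$ of $E$, and their mean is analytic. If $W$ is symmetric, the rest of the spectrum lies above $E+\beta/4$.

\begin{lemma}\label{iter}
There is a numerical constant $\rho\in(0,\frac15)$ such that the following holds for $\kappa=1,\rho,\rho^2,\dots$ and $\alpha$ small. The functions $E_\kappa(P)$ and $E_{\rho\kappa}(P)$ extend analytically to complex $P$ with $|P|\le\rho^2\kappa^{5/9}$. There
\begin{equation}\label{incr}
|E_\kappa(P)-E_\kappa|\le\kappa,\qquad|E_{\rho\kappa}(P)-E_\kappa(P)|\le C\alpha\kappa^{13/9}.
\end{equation}
For real $P$ in this ball, $|E_0(P)-E_\kappa(P)|\le Ce\kappa^{11/9}$.
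\end{lemma}

\begin{proof}
We prove by induction that $E_\kappa$ is a twofold eigenvalue of $H_\kappa$ with a gap of at least $\kappa/10$, and that
\begin{equation}\label{ind}
\pm\eta\cdot v_\kappa\le\kappa^{-5/9}(H_\kappa-E_\kappa+\kappa).
\end{equation}
For $\kappa=1$ this follows from Proposition \ref{hard} and \eqref{vel}. In steps (1) and (2) the constants do not depend on $\rho$, and we assume $e\le\rho^2$.

\medskip\noindent
{\bf(1)} Let $\kappa'$ be $\rho\kappa$ or $0$. Where $F>6$, \eqref{vel} gives $H^+-E_\kappa\ge F/2$. Where $F\le6$, it gives
\begin{equation}\label{free}
H^+-E_\kappa\ge H_\kappa-E_\kappa-K\cdot v_\kappa+F\ge\tfrac12(H_\kappa-E_\kappa+F).
\end{equation}
Put $Q=H^+-E_\kappa+\kappa$. For $F>6$, \eqref{vel} gives $\pm\eta\cdot v^+\le CF^{-1/2}Q$. For $F\le6$, \eqref{vel} gives $\pm\eta\cdot v^+\le C(F+\kappa)^{-1}Q$, while \eqref{ind} and \eqref{free} give $\pm\eta\cdot v^+\le C\kappa^{-5/9}Q$. Taking the geometric mean, we can apply Lemma \ref{soft}(2) with $J=C\kappa^{-5/18}$. So
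\begin{equation}\label{rel}
\|v^+\|_Q\le C\kappa^{-5/9},\quad\|W_1\|_Q\le Ce\kappa^{2/9},\quad\|W_2\|_Q\le Ce^2\kappa,\quad\|Y\|_Q\le Ce .
\end{equation}

\noindent
{\bf(2)} Let $\kappa'=\rho\kappa$. Then $H^+$ has the twofold lowest eigenvalue $E_\kappa$, with a gap of at least $\rho\kappa/2$. Multiply the coupling of the new photons by $g$. The resulting operator is $H^++W$, where
$$W=P\cdot v^++\nu^{-1}P^2+gW_1-2\nu^{-1}g\,P\cdot Y+g^2W_2 .$$
Let $P$ and $g$ be complex, with $|P|\le\rho^2\kappa^{5/9}$ and $e|g|\le\rho^2\kappa^{-2/9}$. Then $\|W\|_Q\le C\rho^2$ by \eqref{rel}. Hence $\|W\|_{Q'}\le C\rho$ for $Q'=H^+-E_\kappa+\rho\kappa$, and the fact quoted above applies with $\beta=\rho\kappa$. At $g=1$ and $P=0$, together with Kramers degeneracy, it gives the multiplicity and the gap for $H_{\rho\kappa}$. It also gives $H_{\rho\kappa}-E_{\rho\kappa}+\rho\kappa\ge Q'/2$.

Let $\Pi$ be the ground state projection of $H_\kappa$. For small real $P$ the eigenvalue $E_\kappa(P)$ remains twofold, and it is even in $P$ by rotation invariance. First order perturbation theory gives $\Pi v_\kappa\Pi=0$. The ratio of $H_\kappa-E_\kappa+\kappa$ to $H_\kappa-E_\kappa+\rho\kappa$ is $1/\rho$ on the range of $\Pi$, and at most $11$ on its complement. So \eqref{ind} implies
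$$\pm\eta\cdot v_\kappa\le C\rho^{-1/2}\kappa^{-5/9}(H_\kappa-E_\kappa+\rho\kappa).$$
Now $v_{\rho\kappa}=v^+-2Y/\nu$ and $v^+=v_\kappa-2K/\nu$. We use \eqref{free} for $F\le6$, and the bound of step (1) for $F>6$. This gives $\|v_{\rho\kappa}\|_{Q'}\le C\rho^{-1/2}\kappa^{-5/9}$. Since $\frac12<\frac59$, we obtain \eqref{ind} at $\rho\kappa$ once $\rho$ is small. We fix such a $\rho$.

\medskip\noindent
{\bf(3)} The mean of the two lowest eigenvalues of $H^++W$ is analytic in $(P,g)$ and lies within $\kappa$ of $E_\kappa$. It is even in $g$, because changing the sign of the new field is a unitary operation. It equals $E_\kappa(P)$ at $g=0$ and $E_{\rho\kappa}(P)$ at $g=1$. The Schwarz lemma in $g^2$ gives \eqref{incr}.

\medskip\noindent
{\bf(4)} Let $\kappa'=0$ and let $P$ be real. The argument for \eqref{free}, applied at $P$, shows that $\is H^+(P)=E_\kappa(P)$. By \eqref{rel} we have $Q\le2(H^+(P)-E_\kappa(P)+\kappa)$ and $\|W_1(P)+W_2\|_Q\le Ce\kappa^{2/9}$. The last assertion follows.
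\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By rotation invariance we may take $P$ along a fixed axis, and all the functions below are even. By \eqref{incr} and the Cauchy estimates, for $|P|\le\rho^2/2$,
$$E_1(P)-E_1(0)=dP^2+O(P^4)$$
with a constant $d$. Comparison with \eqref{disp} at $|P|=\alpha$ gives
$$d=\nu^{-1}\Lambda^{-16\alpha/3\pi}+O(\alpha).$$
The remainder $O(P^4)$ is also $O(\alpha P^2)$. This is clear for $|P|\le\alpha$, and it follows from \eqref{disp} for $|P|\ge\alpha$.

Put $\kappa_i=\rho^i$ and $\Delta_i(P)=E_{\kappa_{i+1}}(P)-E_{\kappa_i}(P)$. For $|P|\le\frac12\rho^2\kappa_i^{5/9}$, the Cauchy estimates give
$$\Delta_i(P)-\Delta_i(0)=d_iP^2+O\big(\alpha\kappa_i^{-7/9}P^4\big),\qquad|d_i|\le C\alpha\kappa_i^{1/3}.$$
Given a real $P$ with $0<|P|\le\rho^2/2$, let $j$ be the largest index with $|P|\le\frac12\rho^2\kappa_j^{5/9}$. Then $\kappa_j$ is comparable to $|P|^{9/5}$. We sum over $i<j$ and use the last assertion of Lemma \ref{iter} at $\kappa_j$. This gives
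$$E_0(P)-E_0(0)=E_1(P)-E_1(0)+P^2\sum_{i=0}^\infty d_i+O\big(e|P|^{11/5}\big).$$
Hence the limit \eqref{meff} exists, and
$$\frac1{2\mass}=d+\sum_id_i=\frac1{2m}\Lambda^{-16\alpha/3\pi}+O(\alpha).$$
In our units $m^{16\alpha/3\pi}=1+O(\alpha)$, and $\Lambda^{16\alpha/3\pi}$ is bounded. Both assertions follow.
\end{proof}

\begin{remark}\label{rem}
(1) The Fock space in \cite{HS} also contains the uncoupled photons with $|k|>\Lambda$. By \eqref{vel} they do not change $E(P)$ for $|P|\le cm$.

(2) If $D^2$ is multiplied out before expanding, individual terms of order $\alpha^2$ have size $\lambda^2$. In the arXiv version of \cite{HI}, the recursion for the third order of the ground state contains the term $3E_{(2)}H_0^{-1}\varphi_{(1)}$, where $E_{(2)}$ is of order $\lambda^2$. This term is missing from the explicit expression used afterwards. That appears to be the origin of the divergence stated there.

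(3) The bound on $\Lambda$ cannot be dropped from our proof, since the remainder in Lemma \ref{par} has size $\Lambda^C\exp(-c/\alpha)$. Theorem \ref{main} makes no claim about larger cutoffs.
\end{remark}

\appendix
\section{Proof of Lemma \ref{graph}}

Regard $G$ as a cubic graph with one external leg at each end of the row and one at each mark. It has $n$ loops and at most $4n$ lines, where ``line'' now means electron line or chord. Removing one line does not disconnect it.

\medskip\noindent
{\bf(1)} \emph{Scales.} A line with momentum $p$ has scale $j\ge0$ if $q2^j\le|p|+q<q2^{j+1}$. Chords have scale at most $L$. Fix the scales $j_\ell$ of all lines and let $j_{\min}$ be the smallest. For $j\ge1$ let $G_j$ consist of the lines of scale at least $j$, with their endpoints. A \emph{component} is a connected component of some $G_j$. Its \emph{legs} are the half-lines at its vertices that do not belong to its lines, external legs included.

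The electron lines of a component $g$ divide its vertices into $I\ge1$ runs of consecutive vertices. Then $g$ has $2I$ electron legs. Let $I'$ be the number of its other legs. The case $(I,I')=(1,0)$ does not occur, because $G$ has no closed interval.

Choose a spanning tree greedily, in decreasing order of scale, taking electron lines first at scale $0$. It contains no chord of scale $0$, and its intersection with each $G_j$ is a spanning forest. Use the momenta of the other $n$ lines as integration variables; the Jacobian is one. A tree line contributes at most $C(q2^{j})^{-1}$, and any other line contributes at most $C(q2^j)^2$. For a component, three times the number of loops minus the number of lines equals $3-2I-I'$. The region with the given scales therefore has $\tau_G$-measure at most
$$C^n\prod_{j\ge1}\ \prod_{g\subset G_j}2^{3-2I-I'}.$$
We have dropped the overall power of $q$, which is $1$ for one mark and $q^{-1}$ for two.

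\medskip\noindent
{\bf(2)} \emph{The weight $\WW$.} Up to a constant, a member $(\ell,c)$ of an admissible family contributes a factor $2$ for each $j$ with $j_\ell<j\le j_c$. Assign this factor to the component of $G_j$ containing $c$. The line $\ell$ lies in one of the $I-1$ gaps between its runs.

For the outer chord we lose a factor $Cn$ and keep only those $j>j_\ell$ with $4nq2^j\le|p_0|$. For such $j$ the first and the last vertex lie in the same component, since otherwise $p_0$ would flow through at most $4n$ lines of smaller scale. We assign the factor to this component.

By admissibility, two members assigned to the same component lie in different gaps. So the integral of $\WW$ over the region is at most
\begin{equation}\label{power}
C^n\prod_{j\ge1}\ \prod_{g\subset G_j}2^{2-I-I'}.
\end{equation}
Call $g$ \emph{marginal} if $(I,I')$ is $(1,1)$ or $(2,0)$. For all other components the exponent is at most $-(2I+I')/6$.

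\medskip\noindent
{\bf(3)} \emph{The forest.} Let $t_g$ be the number of $j$ for which $g$ is a component. Let $\GG$ be the set of marginal components $g\ne G$ with $t_g\ge4$. They are nested or disjoint. Each contains a chord, so $t_g\le L$; likewise $j_{\min}\le L$. There are at most $4n$ distinct components. At a cost $C^n$ we may therefore treat the other marginal components $g\ne G$ as if they were not marginal.

For $g\in\GG\cup\{G\}$, contract to points the maximal elements of $\GG$ strictly contained in $g$. We call the result a \emph{piece}. It has at least one line, at most four legs, and vertices of valence three or four. The loop numbers of all pieces add up to $n$. Let $N$ be the number of pieces that have a loop.

A piece without a loop must consist of two cubic vertices joined by one line. The piece of $G$ is not of this form, since no line disconnects $G$. For $g\in\GG$, marginality forces the joining line to be a chord $c$. We call such a $g$ \emph{exceptional}.

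Let $g$ be exceptional and let $j$ be the smallest scale at which it is a component. Then $j_c\ge j+3$. At each of the two cubic vertices, $k_c$ is the difference of the momenta of the two electron legs. These legs cannot both be lines of $G$, because such lines have scale below $j$. So each of the two vertices carries an external electron leg, and $||k_c|-|p_0||<q2^j$. Thus $p_0$ determines $j_c$ up to $\pm1$. Also, $g$ contains both ends of the row, so it cannot lie inside one cubic vertex of another exceptional piece. There is therefore at most one exceptional component.

\medskip\noindent
{\bf(4)} \emph{The sum over scales.} Fix $G$ and $\GG$. For a vertex $x$ let $j_x$ be the largest scale of a line at $x$. For a line $\ell$ ending at $x$, the difference $j_x-j_\ell$ counts the $j$ at which the half-line $(x,\ell)$ is a leg of a component. Hence
$$j_x-j_\ell=d_{x\ell}+\sum_{g\in\GG:\ (x,\ell)\text{ is a leg of }g}t_g,$$
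where $d_{x\ell}\ge0$ counts the $j$ at which that component is not in $\GG$. Since $G$ is connected, the numbers $d_{x\ell}$, $t_g$ and $j_{\min}$ determine all scales.

By (2) and (3), the product \eqref{power} is at most $C^n2^{-\sum d_{x\ell}/6}$. So the sum over the $d_{x\ell}$ gives $C^n$. If $g$ is exceptional, increasing $t_g$ by one, with the other parameters fixed, increases $j_c$ by one. So this $t_g$ takes at most three values. The remaining $N$ parameters, which include $j_{\min}$, take at most $L+1$ values each. The sum over scales is therefore at most $C^nL^N$.

We have $\chi\le2^{-j_{\min}/2}$. If there are two marks, $G$ itself has $(I,I')=(1,2)$ and contributes $2^{-j_{\min}}$ to \eqref{power}. In both cases the sum over $j_{\min}$ converges, and the bound is $C^nL^{N-1}$.

\medskip\noindent
{\bf(5)} \emph{The sum over diagrams.} Order the half-lines at each vertex of a piece, and also its legs. A piece with $l\ge1$ loops has at most $2l+2$ vertices. There are at most $C^l$ choices for a spanning tree rooted at the first leg, including the types of the vertices. There are at most $(2l+4)^4(2l)^l$ ways to select the legs among the remaining half-lines and to pair the rest. So there are at most $C^ll^{l-1}\le C^ln^{l-1}$ such pieces.

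The pair $(G,\GG)$ is determined by the list of its pieces in depth-first order. The list of loop numbers can be chosen in at most $C^n$ ways. Hence there are at most $C^nn^{n-N}$ pairs $(G,\GG)$ with a given $N$. Since
$$\sum_{N=1}^nn^{n-N}L^N\le(n+L)^n,\qquad\sum_{N=1}^nn^{n-N}L^{N-1}\le(n+L)^{n-1},$$
assertions (1) and (2) of the lemma follow.

If $\WW$ is omitted, the exponent is $3-2I-I'$, and only $(I,I')=(1,1)$ is marginal. There is then no exceptional component and no outer chord, so the values of the external momenta play no role. The vertex sets of the elements of $\GG\cup\{G\}$ are distinct vertex parts. Hence $N\le n-1$ if $G$ has fewer than $n$ vertex parts. Since $\sum_{N<n}n^{n-N}L^N\le n(n+L)^{n-1}$, assertion (3) follows. \qed

\begin{thebibliography}{99}

\bibitem{HS} F. Hiroshima and H. Spohn, Mass renormalization in nonrelativistic quantum electrodynamics, {\it J. Math. Phys.} {\bf46} (2005), 042302; math-ph/0310043.

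\bibitem{HaS} C. Hainzl and R. Seiringer, Mass renormalization and energy level shift in non-relativistic QED, {\it Adv. Theor. Math. Phys.} {\bf6} (2002), 847--871.

\bibitem{BCFS} V. Bach, T. Chen, J. Fr\"ohlich and I. M. Sigal, The renormalized electron mass in non-relativistic quantum electrodynamics, {\it J. Funct. Anal.} {\bf243} (2007), 426--535.

\bibitem{Ch} T. Chen, Infrared renormalization in non-relativistic QED and scaling criticality, {\it J. Funct. Anal.} {\bf254} (2008), 2555--2647.

\bibitem{FP} J. Fr\"ohlich and A. Pizzo, Renormalized electron mass in nonrelativistic QED, {\it Commun. Math. Phys.} {\bf294} (2010), 439--470.

\bibitem{Fu} S. Futakuchi, The effective mass of the Pauli--Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization, arXiv:2610.34125, preprint, 2026.

\bibitem{LL} E. H. Lieb and M. Loss, A bound on binding energies and mass renormalization in models of quantum electrodynamics, {\it J. Stat. Phys.} {\bf108} (2002), 1057--1069.

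\bibitem{HI} F. Hiroshima and K. R. Ito, Mass renormalization in non-relativistic quantum electrodynamics with spin 1/2, {\it Rev. Math. Phys.} {\bf19} (2007), 405--454; math-ph/0412026.

\bibitem{Le} J.-M. L\'evy-Leblond, Nonrelativistic particles and wave equations, {\it Commun. Math. Phys.} {\bf6} (1967), 286--311.

\bibitem{FMRS} J. Feldman, J. Magnen, V. Rivasseau and R. S\'en\'eor, Bounds on completely convergent Euclidean Feynman graphs, {\it Commun. Math. Phys.} {\bf98} (1985), 273--288.

\bibitem{CR} C. de Calan and V. Rivasseau, Local existence of the Borel transform in Euclidean $\Phi^4_4$, {\it Commun. Math. Phys.} {\bf82} (1981), 69--100.

\bibitem{LAK} L. D. Landau, A. A. Abrikosov and I. M. Khalatnikov, An asymptotic expression for the electron Green function in quantum electrodynamics, {\it Dokl. Akad. Nauk SSSR} {\bf95} (1954), 773.

\bibitem{Pi} A. Pizzo, One-particle (improper) states in Nelson's massless model, {\it Ann. Henri Poincar\'e} {\bf4} (2003), 439--486.

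\bibitem{LMS} M. Loss, T. Miyao and H. Spohn, Kramers degeneracy theorem in nonrelativistic QED, {\it Lett. Math. Phys.} {\bf89} (2009), 21--31.

\bibitem{Ka} T. Kato, {\it Perturbation Theory for Linear Operators}, 2nd ed., Springer, 1976.

\end{thebibliography}
\end{document}
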